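# Harmonic volume and the minimal class: a short proof that the integral Hodge conjecture fails for abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Engel, de Gaay Fortman and Schreieder proved that no odd multiple of the minimal curve class is algebraic on a very general principally polarized abelian variety of dimension at least 4, or on the intermediate Jacobian of a very general cubic threefold. We give a short proof of these theorems and of the underlying theorem on matroidal families. It takes place entirely on smooth fibres. The ingredients are an isoperimetric inequality in the real 3-torus, Artin vanishing, and a count of pairs of disjoint edges in $K_5$ and $K_{3,3}$.

## 1. Introduction

We work over $\mathbb C$. For a principally polarized abelian variety (ppav) $(X,\Theta)$ of dimension $g$, put $\theta_c=[\Theta]^c/c!\in H^{2c}(X,\mathbb Z)$. The *minimal class* $\theta\in H_2(X,\mathbb Z)$ is the Poincaré dual of $\theta_{g-1}$. Algebraic cycles have integer coefficients.

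We reprove the two main theorems of Engel, de Gaay Fortman and Schreieder [EGS, Theorems 1.1 and 1.3].

**Theorem 1.** *Let $(X,\Theta)$ be a very general ppav of dimension $g\ge4$, and let $2\le c\le g-1$. The class of every algebraic cycle of codimension $c$ on $X$ is an even multiple of $\theta_c$.*

**Theorem 2.** *On the intermediate Jacobian of a very general cubic threefold, the class of every algebraic 1-cycle is an even multiple of $\theta$.*

By Voisin [Vo], Theorem 2 implies that a very general cubic threefold is not stably rational.

Both theorems come from a statement about degenerations. A finite family $(y_s)_{s\in S}$ in $\mathbb Z^g$ is *unimodular* if every subfamily generates a saturated sublattice. The matroids of unimodular families are the regular matroids. Put $M=(\Delta^*)^S$, with coordinates $t_s=e^{2\pi iz_s}$. A family of ppavs over $M$ is *matroidal* if, in some symplectic basis, its monodromy around $t_s=0$ is
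$$\begin{pmatrix}1&d_s\,y_sy_s^T\\0&1\end{pmatrix}$$
for a unimodular family $(y_s)$ and integers $d_s\geq 1$. Concretely, its fibres are $X_t=\mathbb C^g/(\mathbb Z^g+\Omega(z)\mathbb Z^g)$, where the period matrix satisfies
$$\Omega(z+k)=\Omega(z)+\sum_s k_sd_s\,y_sy_s^T\qquad(k\in\mathbb Z^S).\tag{1}$$

**Theorem 3.** *Let $\mathcal X\to B$ be a principally polarized abelian scheme over an irreducible variety. Suppose that its pullback under some holomorphic map $h\colon M\to B$ is matroidal, with a matroid that is not cographic. Then no odd multiple of $\theta$ is algebraic on a very general fibre of $\mathcal X\to B$.*

### Previous work

Theorem 3 is [EGS, Theorem 1.6] when $h$ is an open embedding and the $y_s$ span $\mathbb Z^g$. The proof there has five stages:

1. It constructs regular Mumford models, in the companion paper [EGS2].
2. It resolves their base changes while tracking dual complexes.
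3. It moves the curve into general position and glues the dual graphs of its limits.
4. It passes to "Albanese graphs" and performs a 2-power descent.
5. It concludes by a computer calculation.

Engel and Schreieder [ES] replaced the last stage by an argument by hand, and proved divisibility by all primes $p\le(c+1)/2$ in Theorem 1. They rely on [EGS] for the other stages. This combination is the simplest earlier proof that I know.

### What is new

The proof below needs none of these five stages and quotes no result of [EGS] or [ES]. It also covers non-maximal degenerations, where the $y_s$ do not span. That case was expected but left unproved in [EGS, Remark 4.2]. We do not treat odd primes.

The idea is as follows. Three pairwise orthogonal classes in $H^1(X,\mathbb Z)$ map a curve of class $m\theta$ to a null-homologous surface in $(\mathbb R/\mathbb Z)^3$. This surface encloses a volume in $\mathbb R/\mathbb Z$. The volume is a linear function of the wedge product of the three classes, up to an explicit correction $m\kappa/2$. It is also close to zero when the surface has small area (§2).

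In suitable regions of $M$, rounding therefore gives invariants in $\mathbb Z/4$ (§4). They live on an uncontrolled finite cover, and a short averaging lemma brings them down to $M$ (§3). Summing them in two ways gives $2m=0$ in $\mathbb Z/4$ (§5).

The use of matroidal degenerations, the reduction to $K_5$ and $K_{3,3}$, and the deductions in §6 are ideas of [EGS]. The enclosed volume is B. Harris's harmonic volume [Ha]. The final count is modelled on van Kampen's obstruction to planarity [vK]. The averaging lemma was suggested by Bhatt's use of perverse sheaves on finite covers [Bh].

### Standard results used for Theorem 3

**(A) Spreading out.** Let $\mathcal X\to B$ be a principally polarized abelian scheme over an irreducible variety. The locus where $m\theta_c$ is algebraic is a countable union of closed subvarieties of $B$.

If $m\theta$ is algebraic on every fibre, there is a finite étale cover of a dense open subset of $B$ carrying smooth projective families of curves $\mathcal C_j$, with morphisms to $\mathcal X$ over $B$, such that a fixed integer combination $\sum c_j\mathcal C_j$ has class $m\theta$ in each fibre. These facts follow from the properness and countability of the components of the relative Hilbert scheme, and generic smoothness.

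**(B) Artin vanishing** [KS, Theorem 10.3.8]. If $\mathcal F$ is an analytically constructible sheaf of abelian groups on a Stein manifold, then $H^k(\mathcal F)=0$ for $k>\dim_{\mathbb C}\operatorname{supp}\mathcal F$.

**(C) Regular matroids.** A regular matroid that is not cographic has the graphic matroid of $K_5$ or $K_{3,3}$ as a minor (Tutte; [Ox, Corollary 13.3.4]). Two unimodular families with the same matroid differ by signs and an isomorphism of the lattices they generate (Camion; [Ox, Proposition 6.4.1 and Lemma 13.1.6]).

## 2. Harmonic volume

Let $X=\mathbb C^g/(\mathbb Z^g+\Omega\mathbb Z^g)$ and $Y=\operatorname{Im}\Omega$. Write points of $X$ as $a+\Omega b$ with $a,b\in(\mathbb R/\mathbb Z)^g$. We identify cohomology classes with translation-invariant forms. For $u,y\in\mathbb Z^g$ put
$$\alpha_u=\sum_i u_i\,da_i,\qquad \beta_y=\sum_i y_i\,db_i .$$
The flat Kähler metric with Kähler form $[\Theta]=\sum da_i\wedge db_i$ gives
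$$\|\beta_y\|^2=y^TY^{-1}y,\qquad \|\alpha_u\|^2=u^TYu+u^T(\operatorname{Re}\Omega)Y^{-1}(\operatorname{Re}\Omega)u.\tag{2}$$
The class $\theta$ is represented by the topological cycle $Z=\sum_i Z_i$, where $Z_i$ is the real subtorus with coordinates $(a_i,b_i)$.

An *isotropic triple* is a triple $\xi=(\xi_1,\xi_2,\xi_3)$ in $H^1(X,\mathbb Z)$ with $\int_Z\xi_j\wedge\xi_k=0$ for all $j,k$. We write
$$[\xi]=\xi_1\wedge\xi_2\wedge\xi_3,\qquad |\xi|=\sum_{j<k}\|\xi_j\|\,\|\xi_k\| .$$
Let
$$\pi_i=\int_{Z_i}(\xi_2\wedge\xi_3,\ \xi_3\wedge\xi_1,\ \xi_1\wedge\xi_2)\in\mathbb Z^3,$$
so that $\sum\pi_i=0$, and define
$$\kappa(\xi)=\#\{i:\pi_i\notin2\mathbb Z^3\}\bmod 2.$$

For example, suppose $y\cdot u=y'\cdot u=0$. Then $(\beta_y,\beta_{y'},\alpha_u)$ is isotropic and $\pi_i=u_i(-y_i',y_i,0)$. The index $i$ contributes $u_i(y_i+y_i'+y_iy_i')$ to $\kappa$, so
$$\kappa(\beta_y,\beta_{y'},\alpha_u)=\sum_i y_iy_i'u_i \bmod 2.\tag{3}$$

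An isotropic triple defines a homomorphism $\xi\colon X\to T=(\mathbb R/\mathbb Z)^3$ with $\xi^*dx_j=\xi_j$. Let $C$ be a smooth singular 2-cycle whose class is a multiple of $\theta$. Then $\xi_*C$ is null-homologous, so it bounds a smooth singular 3-chain. Counting preimages with signs, this chain defines an integrable function $\phi\colon T\to\mathbb Z$. By Stokes' theorem, every smooth function $F$ on $T$ satisfies
$$\int_T\phi\,\partial_1F=\int_C(F\circ\xi)\ \xi_2\wedge\xi_3,\tag{4}$$
and similarly after cyclic permutation of the indices. These equations determine $\phi$ almost everywhere, up to an integer constant. The *harmonic volume* is
$$\operatorname{vol}_C(\xi)=\int_T\phi\ \in\mathbb R/\mathbb Z.$$

**Lemma 4.** *Let $C=\sum c_jC_j$ have class $m\theta$, where the $C_j$ are smooth projective curves mapping holomorphically to $X$. Put $A=\sum|c_j|\,(\Theta\cdot C_j)$.*

*(a) The distance from $\operatorname{vol}_C(\xi)$ to $0$ in $\mathbb R/\mathbb Z$ is at most $A|\xi|$.*

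*(b) There is a homomorphism $H^3(X,\mathbb Z)\to\mathbb R/\mathbb Z$ that sends $[\xi]$ to $\operatorname{vol}_C(\xi)+\frac m2\kappa(\xi)$ for every isotropic triple $\xi$.*

*Proof.* (a) The area of $C_j$ is $\Theta\cdot C_j$. By (4), the distribution $\partial_1\phi$ is therefore a measure of total variation at most $A\|\xi_2\|\|\xi_3\|$. The same holds cyclically. Hence
$$\int_T|\phi(x+x')-\phi(x)|\,dx\le A|\xi|\qquad\text{for all }x'\in[0,1]^3,$$
as one sees by mollifying $\phi$ and moving one coordinate at a time. Averaging over $x'$ gives $\int_T|\bar\phi-\phi|\le A|\xi|$, where $\bar\phi=\int_T\phi$. Since $\phi$ takes integer values, the integrand is everywhere at least $\operatorname{dist}(\bar\phi,\mathbb Z)$.

(b) Choose a smooth 3-chain $\Gamma$ in $X$ with $\partial\Gamma=C-mZ$. Then
$$\operatorname{vol}_C(\xi)=\int_\Gamma[\xi]+m\operatorname{vol}_Z(\xi).$$
Integration over $\Gamma$ is the required homomorphism, provided that $\operatorname{vol}_Z(\xi)=\kappa(\xi)/2$.

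To prove this, discard the indices with $\pi_i=0$. Write $\pi_i=k_i\rho_i$ with $k_i\geq1$ and $\rho_i\in\mathbb Z^3$ primitive. Then $\xi(Z_i)$ is the subtorus $\{\rho_i\cdot x\in\mathbb Z\}$. Let $\mu_i$ be its Haar probability measure. For the cycle $Z$, equation (4) reads $\nabla\phi=-\sum\pi_i\mu_i$. Now consider
$$\psi(x)=\sum_i k_i\{\rho_i\cdot x\},$$
where braces denote the fractional part. Since $\sum\pi_i=0$, the function $\psi$ takes integer values, and
$$\nabla\psi=\sum_i\pi_i(1-\mu_i)=\nabla\phi.$$
So $\operatorname{vol}_Z(\xi)=\int_T\psi=\frac12\sum k_i$ in $\mathbb R/\mathbb Z$. Finally, $k_i$ is odd exactly when $\pi_i\notin2\mathbb Z^3$. ∎

## 3. Averaging over a finite cover

The curves given by (A) exist only over a finite cover. Its degree may be even, so summing over its sheets may destroy information modulo 2. The next lemma gives a substitute that behaves as if the degree were one.

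Let $D\subsetneq M$ be a closed analytic subset, and let $\tau\colon M'\to M\setminus D$ be a finite surjective covering map. For $Q\subset\mathbb R_{>0}^S$ put
$$M_Q=\{t\in M:\operatorname{Im}z\in Q\}\cong Q\times(S^1)^S,\qquad M'_Q=\tau^{-1}(M_Q\setminus D).$$
For a single point $\ell$ we write $M_\ell$ and $M'_\ell$.

**Lemma 5.** *There are additive maps*
$$\operatorname{av}_\ell\colon\{\text{locally constant functions }M'_\ell\to\mathbb Z/4\}\longrightarrow\mathbb Z/4\qquad(\ell\in\mathbb R^S_{>0})$$
*with the following properties.*

*(a) Each constant function is sent to its value.*

*(b) If $Q$ is convex and $f$ is locally constant on $M'_Q$, then $\operatorname{av}_\ell(f)$ is independent of $\ell\in Q$.*

*Proof.* Let $N=|S|$, let $j\colon M\setminus D\to M$ be the inclusion, and put $\mathcal G=j_!\tau_*\mathbb Z$. Summing over the sheets gives the first of two exact sequences of constructible sheaves:
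$$0\to\mathcal K\to\mathcal G\to j_!\mathbb Z\to0,\qquad 0\to j_!\mathbb Z\to\mathbb Z_M\to\mathbb Z_D\to0 .$$
The manifold $M$ is Stein of dimension $N$, and $\dim D<N$. So (B) gives $H^{N+1}(M,\mathcal K)=0$ and $H^N(M,\mathbb Z_D)=0$. It follows that
$$H^N(M,\mathcal G)\to H^N(M,\mathbb Z)=\mathbb Z$$
is surjective. Fix a preimage $\eta$ of the generator that has value $1$ on the tori $M_\ell$.

A locally constant function $f\colon M'_Q\to\mathbb Z/4$ defines a morphism of sheaves $\operatorname{tr}_f\colon\mathcal G|_{M_Q}\to\mathbb Z/4$. On the stalk at $t\notin D$ it is
$$(c_x)_{x\in\tau^{-1}(t)}\mapsto\sum_x c_xf(x),$$
and on $D$ the stalks of $\mathcal G$ are zero. This construction is additive in $f$ and commutes with shrinking $Q$. Define
$$\operatorname{av}_\ell(f)=\big\langle \operatorname{tr}_f(\eta|_{M_\ell}),[M_\ell]\big\rangle .$$
Property (a) holds by the choice of $\eta$. In (b) we evaluate the single class $\operatorname{tr}_f(\eta|_{M_Q})\in H^N(M_Q,\mathbb Z/4)$ on homologous tori. ∎

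## 4. Invariants modulo 4

We begin the proof of Theorem 3. By (A), it suffices to assume that $m\theta$ is algebraic on every fibre and to show that $m$ is even. Replacing each $t_s$ by $t_s^4$, we may assume that $4\mid d_s$.

By (C), there is a partition $S=E\sqcup S_{\rm con}\sqcup S_{\rm del}$ such that contracting $S_{\rm con}$ and deleting $S_{\rm del}$ gives the matroid of a graph $K\in\{K_5,K_{3,3}\}$ with edge set $E$. Label its vertices $V=\{0,1,\dots,r\}$. Let $L$ be the lattice generated by the $y_s$ with $s\in S_{\rm con}$.

Let $\epsilon_1,\dots,\epsilon_g$ be the standard basis of $\mathbb Z^g$, and put $\epsilon_0=0$. For an edge $e$ oriented from $v$ to $w$, put $\epsilon_e=\epsilon_w-\epsilon_v$. The images of the $y_e$ in the lattice $\mathbb Z^g/L$ form a unimodular family with the matroid of $K$. By (C), after a change of basis in $GL_g(\mathbb Z)$ we have
$$L\subset\langle\epsilon_{r+1},\dots,\epsilon_g\rangle,\qquad y_e\equiv\pm\epsilon_e \pmod L\quad(e\in E).\tag{5}$$

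Put $u_v=\epsilon_v$ for $v\neq0$, and $u_0=-(\epsilon_1+\dots+\epsilon_r)$. For $W\subset V$ put $u_W=\sum_{v\in W}u_v$, and let $\partial W$ be the set of edges with exactly one end in $W$. Then
$$u_V=0,\qquad u_W\perp L,\qquad u_W\cdot\epsilon_e=0\ \text{ for }e\notin\partial W.\tag{6}$$

A *symbol* $\sigma=(e,f,W)$ consists of a subset $W\subset V$ and two oriented edges $e,f\notin\partial W$. We attach to it
$$[\sigma]=(\epsilon_e\wedge\epsilon_f)\otimes u_W\in\textstyle\bigwedge^2\mathbb Z^g\otimes\mathbb Z^g,\qquad \kappa(\sigma)=\sum_i(\epsilon_e)_i(\epsilon_f)_i(u_W)_i\bmod2 .$$
Symbols $(e_j,f_j,W_j)$ are *compatible* if none of the edges $e_j,f_j$ lies in any of the sets $\partial W_k$.

**Proposition 6.** *There is a function $n$ from symbols to $\mathbb Z/4$ with the following properties.*

*(a) $n(\sigma)\equiv m\,\kappa(\sigma)\pmod2$.*

*(b) If compatible symbols satisfy $\sum c_j[\sigma_j]=0$, with $c_j\in\mathbb Z$ and $\sum|c_j|\le12$, then $\sum c_j\,n(\sigma_j)=0$.*

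*Proof.* **Step 1: lifting the harmonic volume.** Replace $B$ by the Zariski closure of $h(M)$, which is irreducible. Apply (A) and pull back to $M$. We get a closed analytic subset $D\subsetneq M$ and a finite covering $M_1\to M\setminus D$ that carries a family of cycles $C$ as in Lemma 4, with $A$ constant.

Each choice of $z$ above $t$ gives coordinates $(a,b)$ on $X_t$. By (1), replacing $z$ by $z+k$ leaves every $\beta_y$ unchanged and replaces $\alpha_u$ by
$$\alpha_u-4\beta_{y(k,u)},\qquad\text{where } y(k,u)=\sum_s k_s\tfrac{d_s}{4}(y_s\cdot u)\,y_s\in\mathbb Z^g.\tag{7}$$
In particular, the basis of $H^1(X_t,\mathbb Z)$ does not change modulo 2. So $\kappa(\xi)$ is independent of the choice of $z$.

Let $P_t\subset H^3(X_t,\mathbb Z)$ be the subgroup generated by the classes $[\xi]$ of isotropic triples. These lattices form a local system. By Lemma 4(b), each point of $M_1$ above $t$ determines a homomorphism
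$$P_t\to\mathbb R/2\mathbb Z,\qquad[\xi]\mapsto2\operatorname{vol}_C(\xi)+m\kappa(\xi).$$
It varies continuously. Indeed, the families of curves are locally $C^\infty$-trivial, so $\xi_*C$ moves by a smooth homotopy, and $\operatorname{vol}_C(\xi)$ changes by the volume swept out.

The lifts of this homomorphism to homomorphisms $\lambda\colon P_t\to\mathbb R/4\mathbb Z$ form a covering $M'\to M_1$ of degree $2^{\operatorname{rk}P_t}$. We will apply Lemma 5 to $M'\to M\setminus D$. By Lemma 4(a), at every point of $M'$,
$$\lambda[\xi]\ \text{ lies within }2A|\xi|\text{ of an element of }\mathbb Z/4\text{ that has parity }m\kappa(\xi).\tag{8}$$

**Step 2: the period matrix.** By (1),
$$\Omega(z)=\sum_sd_sz_s\,y_sy_s^T+\Omega_0(t)$$
with $\Omega_0$ holomorphic on $M$. We recall why $\Omega_0$ extends to $\Delta^S$. For $u\in\mathbb Z^g$, the function $\exp(2\pi i\,u^T\Omega u)$ is single-valued, bounded and nowhere zero on $M$. It is therefore a monomial times a unit on $\Delta^S$, and the exponents are its winding numbers $d_s(y_s\cdot u)^2$. So $u^T\Omega_0u$ extends holomorphically for every $u$, and hence so does $\Omega_0$.

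If $u\in\mathbb R^g\setminus\{0\}$ is orthogonal to all $y_s$, the harmonic function $u^T(\operatorname{Im}\Omega_0)u$ is positive on $M$. By the minimum principle it is positive at $0$. Thus $\operatorname{Im}\Omega_0(0)+\ell_0\sum d_sy_sy_s^T$ is positive definite for large $\ell_0$. Enlarging $\ell_0$, we find $\delta>0$ such that
$$Y\ \geq\ \delta\cdot\mathrm{Id}+\sum_s(\operatorname{Im}z_s-\ell_0)\,y_sy_s^T\qquad\text{whenever all }\operatorname{Im}z_s\ge\ell_0.\tag{9}$$
On this region $\Omega_0$ is bounded.

**Step 3: regions where the volume is small.** Let $R>0$. For a symbol $\sigma=(e,f,W)$, let $Q_\sigma$ be the face of the cube $[\ell_0,\ell_0+R]^S$ defined by
$$\ell_s=\ell_0+R\ \text{ for }s\in S_{\rm con}\cup\{e,f\},\qquad \ell_s=\ell_0\ \text{ for }s\in S_{\rm del}\cup\partial W .$$
Suppose that $\operatorname{Im}z\in Q_\sigma$ and that all $|\operatorname{Re}z_s|<1$. As $R\to\infty$, the following estimates hold uniformly in such $z$.

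* The matrices $\operatorname{Re}\Omega$ and $Y^{-1}$ are bounded. So $\|\beta_y\|=O(1)$ for each fixed $y$.
* For $s\in S_{\rm con}\cup\{e,f\}$, (9) gives $Y\ge R\,y_sy_s^T$, and hence $y_s^TY^{-1}y_s\le1/R$. By (2) and (5), the norms of $\beta_{\epsilon_e}$ and $\beta_{\epsilon_f}$ are $O(R^{-1/2})$.
* By (5) and (6), $y_s\cdot u_W=0$ unless $s\in S_{\rm del}\cup\partial W$. So $u_W^TYu_W$ is bounded, and $\|\alpha_{u_W}\|=O(1)$ by (2).

Consider the finitely many isotropic triples
$$\xi_\sigma=(\beta_{\epsilon_e},\beta_{\epsilon_f},\alpha_{u_W}),\qquad \xi_{\sigma,k}=(\beta_{\epsilon_e},\beta_{\epsilon_f},\beta_{y(k,u_W)})\quad(k\in\{-1,0,1\}^S).$$
Each satisfies $|\xi|=O(R^{-1/2})$. Fix $R$ so large that $2A|\xi|<1/20$ for all these triples, for every symbol $\sigma$ and every $z$ as above.

**Step 4: rounding and averaging.** At a point of $M'_{Q_\sigma}$, choose $z$ with all $|\operatorname{Re}z_s|<1$. Let $n_\sigma\in\mathbb Z/4$ be the element nearest to $\lambda[\xi_\sigma]$. By (8) and (3), it lies within $1/20$ of $\lambda[\xi_\sigma]$ and has parity $m\kappa(\sigma)$.

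By (7), another choice $z+k$ changes $\lambda[\xi_\sigma]$ by $-4\lambda[\xi_{\sigma,k}]$. By (8), this change lies within $4/20$ of $0$ in $\mathbb R/4\mathbb Z$. The two rounded values are then less than $6/20$ apart, so they are equal. Since $z$ can locally be chosen continuously, $n_\sigma$ is a well-defined locally constant function on $M'_{Q_\sigma}$. Put
$$n(\sigma)=\operatorname{av}_\ell(n_\sigma)\qquad(\ell\in Q_\sigma).$$
By Lemma 5(b), this does not depend on $\ell$.

The function $2n_\sigma$ is the constant $2m\kappa(\sigma)\in\mathbb Z/4$. So $2n(\sigma)=2m\kappa(\sigma)$ by Lemma 5(a), which proves (a).

For (b), compatibility ensures that the faces $Q_{\sigma_j}$ have a common point $\ell$. At each point of $M'_\ell$, use the same $z$ for all $j$. Then $\sum c_j[\xi_{\sigma_j}]=0$, so $\sum c_j\lambda[\xi_{\sigma_j}]=0$. Hence $\sum c_jn_{\sigma_j}\in\mathbb Z/4$ lies within $12/20$ of $0$, and therefore vanishes on $M'_\ell$. Applying $\operatorname{av}_\ell$ proves (b). ∎

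## 5. The count

Call two edges *disjoint* if they have no common vertex. Write $\bar e$ for the set of ends of $e$, and write $v$ for $\{v\}$. The definition of $\kappa$ gives two facts.

* If $e$ and $f$ are disjoint, then $\kappa(e,f,W)=0$, because $\epsilon_e$ and $\epsilon_f$ have disjoint supports.
* If $e$ and $f$ are distinct adjacent edges of $K-v$, then $\kappa(e,f,v)$ is $1$ for $v=0$ and is $0$ for $v\ne0$.

By Proposition 6(b), reversing an edge or exchanging $e$ and $f$ changes the sign of $n(e,f,W)$. For disjoint $e,f$, Proposition 6(a) gives $n(e,f,W)\in\{0,2\}$. So for disjoint edges this number depends neither on their order nor on their orientations.

We now use three relations. Each involves compatible symbols and has $\sum|c_j|\le12$.

**One relation for each pair of disjoint edges $e,f$.** Since $u_V=0$,
$$n(e,f,\bar e)+n(e,f,\bar f)+\sum_{v\notin\bar e\cup\bar f}n(e,f,v)=0.\tag{10}$$

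**One relation for each edge $e$.** The edges disjoint from $e$ form a cycle: a triangle in $K_5$, and a quadrilateral in $K_{3,3}$. Orienting them cyclically, we have $\sum\epsilon_f=0$. Hence
$$\sum_{f\text{ disjoint from }e}n(e,f,\bar e)=0.\tag{11}$$

**One relation for each vertex $v$.** If $K=K_5$, then $K-v=K_4$. Let $p_1,p_2,p_3$ be the vectors $\epsilon_e$ of the three edges leaving one vertex of $K-v$. With indices modulo 3,
$$\sum_jp_j\wedge(p_{j+1}-p_{j+2})=2\sum_jp_j\wedge p_{j+1}.$$
If $K=K_{3,3}$, then $K-v$ has vertices $x,x'$ on one side and $w_1,w_2,w_3$ on the other. Put $p_j=\epsilon_{w_j}-\epsilon_x$ and $q_j=\epsilon_{w_j}-\epsilon_{x'}$. Since $q_j-p_j$ is independent of $j$,
$$\sum_{j\ne k}p_j\wedge q_k=2\sum_jp_j\wedge q_j.$$

In both identities, the left side has one term for each unordered pair of disjoint edges of $K-v$. The right side is twice a sum over three pairs of distinct adjacent edges. Tensoring with $u_v$ and applying both parts of Proposition 6 gives
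$$\sum_{\substack{\{e,f\}\text{ disjoint}\\ \text{in }K-v}}n(e,f,v)=\begin{cases}6m&\text{if }v=0,\\0&\text{if }v\ne0.\end{cases}\tag{12}$$

Now add (10) over all unordered pairs of disjoint edges. The first two terms add up to the sum of (11) over all edges, which is $0$. The remaining terms add up to the sum of (12) over all vertices, which is $6m$. Therefore $6m=0$ in $\mathbb Z/4$, so $m$ is even. This proves Theorem 3. ∎

## 6. Proofs of Theorems 1 and 2

*Proof of Theorem 1.* The ten vectors $\epsilon_e\in\mathbb Z^4$ attached to the edges of $K_5$ form a unimodular family. Its matroid is not cographic, because $K_5$ is not planar. The period matrix
$$\Omega(z)=4\sum_ez_e\,\epsilon_e\epsilon_e^T$$
defines a holomorphic map from $(\Delta^*)^{10}$ to the fine moduli space of four-dimensional ppavs with symplectic level 4 structure. The pullback of the universal family is matroidal. By Theorem 3, there is a four-dimensional ppav $X_0$ on which no odd multiple of $\theta_3$ is algebraic. Since $[\Theta]\cdot\theta_2=3\theta_3$, the same holds for $\theta_2$.

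Let $X$ be a very general ppav of dimension $g\geq4$. By Mattuck's theorem [BL, Theorem 17.4.1], its rational Hodge classes of degree $2c$ are the multiples of $\theta_c$. Since $\theta_c$ is indivisible, every algebraic class of codimension $c$ is $m\theta_c$ for some $m\in\mathbb Z$. By (A) and the very general choice of $X$, this class is then algebraic on every ppav of dimension $g$.

Write $c=c_0+k$ with $c_0\in\{2,3\}$ and $0\le k\le g-4$. Choose ppavs $X_1$ and $X_2$ of dimensions $k$ and $g-4-k$. Restrict the algebraic class $m\theta_c$ from $X_0\times X_1\times X_2$ to $X_0\times X_1\times\{0\}$, and push it forward to $X_0$. The result is $m\theta_{c_0}$, so $m$ is even. ∎

*Proof of Theorem 2.* We use the same degeneration as [EGS]. The Segre cubic threefold has ten nodes. Its universal deformation space is a polydisc $\Delta^{10}$, with smooth fibres over $(\Delta^*)^{10}$. By Gwena [Gw] (see also [EGS2, Examples 2.16 and 4.7]), the intermediate Jacobians of these fibres form a matroidal family. Its matroid is $R_{10}$, which is regular and not cographic.

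Apply Theorem 3, taking for $B$ the space of smooth cubic forms in five variables. It shows that no odd multiple of $\theta$ is algebraic on the intermediate Jacobian of a very general cubic threefold. The monodromy group over $B$ has finite index in $Sp_{10}(\mathbb Z)$ [Be]. Hence, on a very general fibre, every integral Hodge class in $H_2$ is an integer multiple of $\theta$. The theorem follows. ∎
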